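\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Maximal and variation bounds for averages over variable nondegenerate curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the helical maximal theorem with variable coefficients in every dimension $n$, in the sharp range $p>n$. It applies to all small smooth perturbations of the dilates of a nondegenerate curve, and to small curves on Riemannian manifolds and Lie groups. We also obtain variation bounds in the same range of $p$, and a corresponding result for variable finite type submanifolds of any dimension. The main new ingredient is a Kakeya-type estimate, proved by differentiating a branching function on Carnot--Carath\'eodory boxes.
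\end{abstract}

\maketitle

\section{Introduction}

The pointwise theory of averages over curved sets begins with the spherical maximal theorem of Stein \cite{St} and the circular maximal theorem of Bourgain \cite{B1}. Two later extensions concern us here. Jones, Seeger and Wright \cite{JSW} replaced the supremum over the radii by the seminorm
\[
\|a\|_{v_q}=\sup_{L}\sup_{t_1<\dots<t_L}\Big(\sum_{i}|a(t_{i+1})-a(t_i)|^q\Big)^{1/q}.
\]
Sogge \cite{So} removed translation invariance. He proved Bourgain's theorem for families of plane curves with cinematic curvature, such as small geodesic circles on a surface. Zahl \cite{Z} treated plane families with several parameters.

Now let $\gamma$ be a nondegenerate curve in $\R^n$, so that $\det(\gamma',\dots,\gamma^{(n)})\neq0$. The helical maximal function is $\sup_t|\int f(x+t\gamma(s))\chi(s)\,ds|$. For $n=3$, Pramanik and Seeger \cite{PS1} bounded it for large $p$, and the sharp range $p>3$ is due to Ko--Lee--Oh \cite{KLO1} and Beltran--Guo--Hickman--Seeger \cite{BGHS2}. In higher dimensions, Ko--Lee--Oh \cite{KLO2} obtained $p>2n-2$. The sharp local smoothing estimate of Gan--Maldague--Oh \cite{GMO} gave $p>\max\{n,2n-4\}$, which by an example of Beltran and Hickman \cite{BH} is the limit of that method. After work of Oh and Woo \cite{OW}, the sharp range $p>n$ was reached by Gan--Oh--Shin \cite{GOS}. Ghosh and Shuin \cite{GS} determined the $q$-variation bounds in $\R^3$ up to endpoints.

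All these results for $n\ge3$ concern convolution operators. For variable families, the closest earlier results known to us are the fixed-time Sobolev estimates in $\R^3$ of \cite{PS2}. Moreover, Kakeya-type statements in dimensions $n\geq3$ can fail after perturbation \cite{B2,MS}. We show that Sogge's theorem nevertheless has a sharp analogue for curves in every dimension.

Let $U\subset\R^n\times\R$ and $S\subset\R^k$ be open, where $1\le k<n$, and write $z=(x,t)$. For smooth $\Gamma:U\times S\to\R^n$ and $\chi\in C_c^\infty(U\times S)$, set
\[
A_tf(x)=\int f(\Gamma(x,t,s))\chi(x,t,s)\,ds,\qquad Mf=\sup_t|A_tf|,\qquad V_qf(x)=\|t\mapsto A_tf(x)\|_{v_q}.
\]
All hypotheses are imposed on $\supp\chi$. We assume that $d_s\Gamma$ is injective and $d\Gamma$ is surjective. Then
\[
\mathcal K(z,s)=\{v\in\R^{n+1}: d_z\Gamma\,v\in\operatorname{range}d_s\Gamma\}
\]
has dimension $k+1$. Let $X_1(z,s),\dots,X_{k+1}(z,s)$ be a smooth local frame for it. The family has \emph{order $m$} if the vectors $\partial_s^\alpha X_i$, $|\alpha|\le m$, span $\R^{n+1}$ at each point. A family of curves ($k=1$) is \emph{cinematic} if the following two conditions hold.
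\begin{itemize}
\item[(C1)] For each $z$ and all linearly independent $\zeta_1,\zeta_2\in\R^{n+1}$, the function $s\mapsto\det(\ip{\zeta_a}{X_i(z,s)})_{a,i=1,2}$ has no zero of infinite order.
\item[(C2)] For each $\xi\ne0$ and each $y$, the restriction of $\ip\xi{\partial_s\Gamma}$ to the surface $\{\Gamma=y\}$ has no zero of infinite order.
\end{itemize}
These notions do not depend on the frame, or on how each submanifold is parametrized. By compactness they hold uniformly, and they persist under small smooth perturbations.

For example, let $\Gamma=x+t\gamma(s)$ with $t\sim1$, where $\gamma'\neq0$ and $\gamma',\dots,\gamma^{(m+1)}$ span $\R^n$. The vectors $(-\gamma,1)$ and $(\gamma',0)$ form a frame, so the family has order $m$. The determinant in (C1) is, up to sign, the Wronskian of two functions with independent Taylor series. The function in (C2) is $t\ip\xi{\gamma'(s)}$. So the family is cinematic. A nondegenerate curve has $m=n-1$.

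\begin{theorem}\label{main}
Let $\Gamma$ be a cinematic family of curves of order $m$, and let $m+1<p<\infty$. Then there is $q<\infty$ such that
\[
\|Mf\|_{L^p(\R^n)}+\|V_qf\|_{L^p(\R^n)}\lesssim\|f\|_{L^p(\R^n)}.
\]
In particular, this holds for $p>n$ for every small smooth perturbation of the dilates of a nondegenerate curve.
\end{theorem}

The second theorem treats all small scales at once, and submanifolds of any dimension.

\begin{theorem}\label{small}
Let $\Gamma$ be smooth on $\R^n\times(-1,1)\times S$ with $\Gamma(x,0,s)=x$, and let $\chi=\chi(x,s)\in C_c^\infty(\R^n\times S)$. Suppose that on $\supp\chi$ the map $\gamma_x(s)=\partial_t\Gamma(x,0,s)$ is an immersion, and that its $s$-derivatives of orders $1,\dots,m+1$ span $\R^n$. Then there is $t_0>0$ such that, for each $m+1<p<\infty$ and some $q<\infty$, the operators $M$ and $V_q$ taken over $0<t<t_0$ are bounded on $L^p(\R^n)$.

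If $k=1$, $m=n-1$ and $0\le\chi\not\equiv0$, then $M$ is unbounded for $p\le n$.
\end{theorem}

In local coordinates this covers $\exp_x(t\gamma_x(s))$ on a Riemannian manifold and $x\exp(t\gamma(s))$ on a Lie group. For nondegenerate curves, the averages therefore converge almost everywhere as $t\to0$ whenever $f\in L^p$, $p>n$. We do not determine the best $q$, and we claim sharpness in $p$ only for curves with $m=n-1$.

\subsection{Preliminaries}
After a partition of unity, a rotation and a $z$-dependent change of $s$, we may assume
\[
\Gamma(z,s)=(s,Y(z,s)),\qquad \mathcal K(z,s)=\ker d_zY(z,s).
\]
All constants below are uniform over families with uniform derivative bounds and uniform constants in the hypotheses. We write $w_B$ for a rapidly decaying weight adapted to a ball $B$. For compactly supported $a$ we use the embedding \cite{JSW}
\begin{equation}\label{sob}
\|a\|_\infty+\|a\|_{v_p}\lesssim\|a\|_p^{1-1/p}\|a'\|_p^{1/p}.
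\end{equation}
We also need two known inequalities.

\begin{theorem}[{\cite{BDG}, \cite[Section 7]{BGHS1}}]\label{dec}
Let $X$ be a smooth curve in $\R^d$, defined on an interval $J$ of length $\sigma$. Divide $J$ into $N$ equal intervals $I$, and put $h_\zeta=\ip\zeta X$. Let $j\geq1$ and $H>0$. Suppose that each $\zeta\in\supp\widehat{F_I}$ satisfies, for some $s\in I$,
\[
\sigma^j|h_\zeta^{(j)}(s)|\sim H,\qquad \sum_{0\le l<j}\sigma^l|h_\zeta^{(l)}(s)|+\sigma^{j+1}\sup_J|h_\zeta^{(j+1)}|\lesssim HN^{-j}.
\]
Then, for $p\ge2$,
\[
\Big\|\sum_IF_I\Big\|_p^p\lesssim_\epsilon N^{p-1-\frac12\min\{p,\,j(j+1)\}+\epsilon}\sum_I\|F_I\|_p^p .
\]
\end{theorem}

To match this with the cited form, rescale $J$ to $[0,1]$ and map $\zeta$ linearly to the degree $j$ Taylor polynomial of $h_\zeta/H$. The supports are mapped into the $O(N^{-j})$-neighbourhood of the cone $\{c(x-x_0)^j:|c|\sim1\}$, with $x_0$ in the rescaled interval $I$. The statement is $\ell^p$ decoupling for this cone. The case $j=1$ follows by interpolating between $p=2$ and $p=\infty$.

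\begin{theorem}[\cite{BCT}]\label{bct}
Let $p=2d/(d-1)$. Suppose that $\widehat{F_1},\dots,\widehat{F_d}$ are supported in the $R^{-1}$-neighbourhoods of bounded hypersurface patches in $\R^d$, with bounded $C^2$ norms, whose unit normals have determinant $\gtrsim1$ in absolute value. Then, for each ball $B$ of radius $R$,
\[
|B|^{-1}\int_B\prod_i|F_i|^{p/d}\lesssim_\epsilon R^\epsilon\prod_i\Big(|B|^{-1}\int|F_i|^2w_B\Big)^{p/(2d)}.
\]
\end{theorem}

As in \cite{Z}, we interpolate a geometric estimate that loses $\delta^{-\epsilon}$ with a local smoothing estimate at a large exponent. The main novelty is the geometric estimate, proved in Section \ref{sec:kak}. Like the estimates in \cite{OW,GOS}, it is stated for sets with an $n$-dimensional ball condition, but its proof uses no decoupling. It relies on the multiparameter balls of \cite{NSW,TW}, on nilpotent lifting \cite{RS}, and on branching functions in the spirit of \cite{KS,CPZ}. Lemmas \ref{split} and \ref{flat} are modelled on the high entropy method of Einsiedler and Katok \cite{EK}, in which a product structure forces invariance along commutators. Lemma \ref{heis} is an $L^2$ incidence bound of the high--low type \cite{GSW}.

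Local smoothing is proved in Section \ref{sec:ls}. There we iterate decoupling as in \cite{PS2,BHS,KLO2}, and use the broad--narrow method of \cite{BG,LV}. Section \ref{sec:nec} contains the necessary condition, and Section \ref{sec:suf} completes the proofs.

\section{Necessity of $p>n$ in Theorem \ref{small}}\label{sec:nec}

\begin{prop}
In Theorem \ref{small}, let $k=1$, $m=n-1$ and $0\le\chi\not\equiv0$. If $M$ is bounded on $L^p$, then $p>n$.
\end{prop}

\begin{proof}
We adapt Stein's example \cite{St}. Choose $(x_0,s_0)$ with $\chi(x_0,s_0)>0$, and put $\gamma=\gamma_{x_0}$. Rescaling about $x_0$ and Fatou's lemma show that
\[
M_0f(x)=\sup_{1\le t\le2}\int f(x+t\gamma(s))\chi(x_0,s)\,ds
\]
is $L^p$ bounded on nonnegative $f\in C_c$, and hence on nonnegative lower semicontinuous $f$.

Let $e(s)$ be a unit normal to $\gamma',\dots,\gamma^{(n-1)}$. If $\ip\gamma e$ vanished on an interval, differentiation would make $\gamma$ orthogonal there to the basis $e,e',\dots,e^{(n-1)}$, which is impossible. So we may assume $\ip{\gamma(s_0)}{e}\ne0$, where now $e=e(s_0)$. Put
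\[
f(y)=|\ip ye|^{-1/n}\big|\log|\ip ye|\big|^{-1}\one_{\{|y|<C,\ |\ip ye|<1/2\}}.
\]
Then $f\in L^p$ for $p\le n$. For an open set of $x$ there is $t\in[1,2]$ with $\ip{x+t\gamma(s_0)}e=0$. For this $t$ we have $|\ip{x+t\gamma(s)}e|\sim|s-s_0|^n$ near $s_0$, so $M_0f(x)=\infty$.
\end{proof}

\section{Proof of the Kakeya-type estimate}\label{sec:kak}

In this section $k$ is arbitrary. Cubes belong to the standard grid, and $E^\delta$ is the $\delta$-neighbourhood of $E$.

\begin{prop}\label{kak}
Let $\Gamma$ have order $m$. Let $\Omega\subset\R^{n+1}\times\R^k$ be a nonempty union of $\delta$-cubes meeting $\supp\chi$, and let $A$ be its projection to $\R^{n+1}$. Suppose that all slices $\{s:(z,s)\in\Omega\}$, $z\in A$, have measure $\alpha$. Suppose also that $|A\cap B|\lesssim\delta\rho^n$ for all balls $B$ of radius $\rho\ge\delta$. Then
\[
|\Gamma(\Omega)^\delta|\gtrsim_\epsilon\delta^{\epsilon-1}\alpha^m|\Omega| .
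\]
\end{prop}

We argue by contradiction through five lemmas. Suppose there are $\epsilon_0>0$, a sequence $\delta\to0$ and sets $\Omega$ such that
\begin{equation}\label{contra}
|\Gamma(\Omega)^\delta|\le\delta^{\epsilon_0-1}\alpha^m|\Omega|,\qquad\alpha=\delta^{\kappa+o(1)}.
\end{equation}
The family $\Gamma$ may vary with $\delta$, subject to uniform bounds. The symbol $o(1)$ refers to this sequence, and we pass to subsequences freely. Fix $c>0$ small in terms of $\epsilon_0,m,k$.

Consider the $2k+1$ vector fields $\partial_{s_1},\dots,\partial_{s_k}$ and $X_i\cdot\partial_z$ in the variable $\omega=(z,s)$. The fields $X_i\cdot\partial_z$ are tangent to the level sets of $\Gamma$. Let $\mathfrak g$ be the Lie algebra with one generator for each of the $2k+1$ fields and the following relations: the $s$-generators commute, and brackets of length greater than $N=\lceil10/c\rceil$ vanish.

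Choose a basis $(e_j)$ of $\mathfrak g$ that contains the generators, and in which every other element is the bracket of a generator with a basis element. Write $|j|$ for the length of $e_j$, $\deg j\in\mathbb N^{2k+1}$ for its multidegree, and $W_j$ for the corresponding commutator of vector fields. Two indices are in the same \emph{class} if their multidegrees are proportional. Each generator forms a class by itself. Give $\mathfrak g$ the Campbell--Hausdorff product $*$, for which Lebesgue measure is invariant. For small $g=\sum g_je_j$, put $\omega\cdot g=\exp(\sum g_jW_j)\omega$.

Call $w=(w_j)$ \emph{admissible} if $w_l\le w_i+w_j$ whenever $e_l$ occurs in $[e_i,e_j]$. Such vectors form a rational polyhedral cone $\mathcal C$ with nonempty interior. This cone is invariant under translation by the space $\mathcal L$ of \emph{linear weights} $w_j=\ip\ell{\deg j}$. We identify such a weight with $\ell\in\R^{2k+1}$. Inequalities between weights are coordinatewise, and $\one_j$ is the $j$th coordinate vector. Put $M_0=(m+4)N$ and
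\[
\mathcal W=\{w\in\mathcal C: c|j|/2<w_j<2M_0\text{ for all }j\}.
\]
For $w\in\mathcal W$ and a constant $C\geq1$, define
\[
B_w=\{g:|g_j|\le C\delta^{w_j}\},\qquad E_w=\{\omega\cdot g+y:\omega\in E,\ g\in B_w,\ |y|\le C\delta\}.
\]
Let $P_wf(\omega)$ be the average of $f(\omega\cdot g+y)$ over the same $g$ and $y$. We suppress $C$, and allow it to be larger on the larger side of an inclusion or inequality.

Admissibility gives $B_w*B_w\subset B_w$. For $g,g'$ in such boxes, the Campbell--Hausdorff formula gives $(\omega\cdot g)\cdot g'=\omega\cdot(g*g')+O(\delta^2)$; see \cite{NSW,RS}. Hence, for $f\ge0$,
\begin{equation}\label{move}
\omega'\in\{\omega\}_w\quad\Longrightarrow\quad\omega\in\{\omega'\}_w\ \text{ and }\ P_wf(\omega')\lesssim P_wf(\omega).
\end{equation}
The maps $\omega\mapsto\omega\cdot g+y$ have Jacobian $\sim1$, so $\int P_wf\sim\int f$. A box with a larger $C$ is covered by $O(1)$ right translates of the box with $C=1$. Thus changing $C$ changes $|E_w|$ by a bounded factor. Integrating $P_w\one_\Omega$ and $P_w\one_E$ and using \eqref{move}, we get for $E\subset\Omega$ and large $C$
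\begin{equation}\label{two}
|E_w|\inf_EP_w\one_\Omega\lesssim|\Omega|,\qquad |E|\lesssim|E_w|\sup_EP_w\one_E.
\end{equation}

\begin{lemma}\label{unif}
There are $\Omega'\subset\Omega$ with $|\Omega'|=\delta^{o(1)}|\Omega|$ and a nondecreasing Lipschitz function $\varphi:\mathcal W\to(-\infty,0]$ such that, for each large $C$ and locally uniformly in $w$:
\begin{enumerate}
\item[(a)] $P_w\one_\Omega=\delta^{-\varphi(w)+o(1)}$ uniformly on $\Omega'$;
\item[(b)] $|E_w|=\delta^{\varphi(w)+o(1)}|\Omega|$ whenever $E\subset\Omega'$ and $|E|=\delta^{o(1)}|\Omega|$;
\item[(c)] $P_w\one_{\Omega'}\ge\delta^{-\varphi(w)+o(1)}$ on at least half of $\Omega'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Omega$ is a union of $\delta$-cubes, $\delta^{O(1)}\le P_w\one_\Omega\le1$ on $\Omega$. Enumerate the pairs $(w,C)$ with $w$ rational and $C$ an integer. Pigeonhole $P_w\one_\Omega$ dyadically for finitely many of these pairs, their number tending slowly to infinity. A diagonal argument gives $\Omega'$ on which (a) holds for each pair, with some exponent. By \eqref{two}, this exponent is independent of large $C$, and (b) holds. By (b), $\varphi$ is nondecreasing.

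If $w\le w'$, then $P_{w'}\le\delta^{-O(|w-w'|)}P_w$. Comparison with the weights $w\pm\tau(|j|)_j$ now shows that $\varphi$ is Lipschitz, and extends (a) and (b) to all $w$. For (c), apply the second inequality in \eqref{two} to the subset of $\Omega'$ on which $P_w\one_{\Omega'}$ is smaller than a suitable $\delta^{-\varphi(w)+o(1)}$.
\end{proof}

\begin{lemma}\label{super}
Let $u\le w$, $u_j=w_j$ and $h>0$. Suppose that $u$, $w$, $u^-=u-h\one_j$ and $w^-=w-h\one_j$ lie in $\mathcal W$. Then
\[
\varphi(u)-\varphi(u^-)\le\varphi(w)-\varphi(w^-).
\]
\end{lemma}

\begin{proof}
Let $Qf(\omega)$ be the average of $f(\omega\cdot\tau e_j)$ over $|\tau|\lesssim\delta^{w_j-h}$. Since $w^-$ is admissible, conjugation by these elements $\tau e_j$ preserves $B_w$. Consequently $B_{w^-}\subset\bigcup_\tau B_w*\tau e_j$ and $P_{w^-}\lesssim QP_w$. The same holds for $u$.

By (a) and \eqref{move}, $P_w\one_{\Omega'}\le\delta^{-\varphi(w)-o(1)}\one_{\Omega'_w}$. By (c), there is therefore $E\subset\Omega'$ with $|E|\ge|\Omega'|/2$ on which
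\[
Q\one_{\Omega'_w}\ge\mu:=\delta^{\varphi(w)-\varphi(w^-)+o(1)}.
\]
Any $\omega'\in E_{u^-}$ has the form $\omega\cdot b\cdot\tau'e_j+O(\delta)$ with $\omega\in E$ and $b\in B_u$. If $\omega\cdot\tau e_j\in\Omega'_w$, the conjugation property gives $\omega'\cdot(\tau-\tau')e_j\in\Omega'_u$. Hence $Q\one_{\Omega'_u}\gtrsim\mu$ on $E_{u^-}$. Integrating gives $\mu|E_{u^-}|\lesssim|\Omega'_u|$, and (b) finishes the proof.
\end{proof}

\begin{lemma}\label{heis}
Let $e_l=[e_i,e_j]$, $w_l=w_i+w_j$ and $h>0$. Put $w[\tau]=w+\tau_1\one_i+\tau_2\one_j+\tau_3\one_l$ and $\varphi[\tau]=\varphi(w[\tau])$. Suppose that $w[\tau]\in\mathcal W$ whenever $\tau\in[0,h]^3$ and $\tau_3\le\tau_1+\tau_2$. Then, for $0\le\theta\le1$,
\[
\varphi[0,h,h]+\varphi[h,0,h]-\varphi[h,h,h]\le\tfrac12\max_{0\le\tau\le h}\big(\varphi[0,\tau,\tau]-\theta\tau\big)+\tfrac12\max_{0\le\tau\le h}\big(\varphi[\tau,0,\tau]-(1-\theta)\tau\big).
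\]
\end{lemma}

\begin{proof}
Put $B=B_{w[h,h,h]}$ and $\tilde e_a=\delta^{w_a}e_a$ for $a=i,j,l$. Admissibility of $w[0,h,h]$, $w[h,0,h]$ and $w$ shows that bracketing with $\tilde e_i$, $\tilde e_j$ or $\tilde e_l$ preserves $B$. It also shows that $[\tilde e_i,\tilde e_l],[\tilde e_j,\tilde e_l]\in B$. Thus the elements $g(x)=x_1\tilde e_i*x_2\tilde e_j*x_3\tilde e_l$, $|x|\lesssim1$, normalize $B$ and obey the Heisenberg law
\[
g(x)*g(x')\in g(x_1+x_1',\,x_2+x_2',\,x_3+x_3'-x_1'x_2)*B .
\]
Let $S_\omega=\{x\in[-1,1]^3:\omega\cdot g(x)\in\Omega'_{w[h,h,h]}\}$. Let $F_\omega$ and $G_\omega$ be the indicators of the $\delta^h$-neighbourhoods of its images under $x\mapsto(x_2,x_3+x_1x_2)$ and $x\mapsto(x_1,x_3)$, respectively. The localized Radon transform in the plane gains half a derivative on $L^2$ Sobolev spaces. Hence
\begin{equation}\label{radon}
|S_\omega|\le\int_{[-1,1]^3}F_\omega(x_2,x_3+x_1x_2)\,G_\omega(x_1,x_3)\,dx\lesssim\|F_\omega\|_{H^{-\theta/2}}\|G_\omega\|_{H^{-(1-\theta)/2}}.
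\end{equation}
Let $F_{\omega,\rho}$ be the average of $F_\omega$ over discs of radius $\rho$. Summing over dyadic $\rho$, we have
\[
\|F_\omega\|^2_{H^{-\theta/2}}\lesssim\sum_{\delta^h\le\rho\le1}\rho^\theta\|F_{\omega,\rho}\|_2^2\le\sum_{\delta^h\le\rho\le1}\rho^\theta\|F_\omega\|_1\|F_{\omega,\rho}\|_\infty .
\]
Put $E=\Omega'_{w[0,h,h]}$. The Heisenberg law gives $F_\omega(y)\le\one_E(\omega\cdot g(0,y))$ for $y\in\R^2$. So $\int\|F_\omega\|_1\,d\omega\lesssim|E|$.

Next let $\rho=\delta^\tau$. By (a) and \eqref{move}, $\one_E\le\delta^{\varphi[0,h,h]-o(1)}P_{w[0,h,h]}\one_\Omega$. The translates $g(0,y)*B_{w[0,h,h]}$, for $\delta^h$-separated $y$ with $|y|\lesssim\rho$, overlap boundedly. They lie in $B_{w[0,\tau,\tau]}$, whose volume is comparable to the sum of theirs. Averaging over a $\rho$-disc that meets the support of $F_\omega$ therefore gives
\[
\|F_{\omega,\rho}\|_\infty\le\delta^{\varphi[0,h,h]-o(1)}\sup_EP_{w[0,\tau,\tau]}\one_\Omega\le\delta^{\varphi[0,h,h]-\varphi[0,\tau,\tau]-o(1)}.
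\]
With (b), this yields
\[
\int\|F_\omega\|^2_{H^{-\theta/2}}\,d\omega\le|\Omega|\max_{0\le\tau\le h}\delta^{\theta\tau+2\varphi[0,h,h]-\varphi[0,\tau,\tau]-o(1)}.
\]
The bound for $G_\omega$ is analogous. Finally, $\int|S_\omega|\,d\omega=\delta^{\varphi[h,h,h]+o(1)}|\Omega|$. Integrate \eqref{radon} in $\omega$ and apply Cauchy--Schwarz.
\end{proof}

A \emph{blow-up} at $\ell\in\mathcal L\cap\mathcal W$ is a locally uniform limit
\[
\Phi(v)=\lim\eta^{-1}\big(\varphi(\ell+\eta v)-\varphi(\ell)\big),\qquad v\in\mathcal C,
\]
along a sequence of dyadic $\eta\to0$. Every such sequence has a subsequence along which the limit exists. Each blow-up is nondecreasing and Lipschitz, and satisfies the inequalities of Lemmas \ref{super} and \ref{heis} on $\mathcal C$.

\begin{lemma}\label{split}
For almost every $\ell$, each blow-up at $\ell$ is a sum $\Phi(v)=\sum_{\mathfrak c}\Phi_{\mathfrak c}(v|_{\mathfrak c})$ over the classes $\mathfrak c$, with $\Phi_{\mathfrak c}$ nondecreasing and $\Phi_{\mathfrak c}(0)=0$. For each generator $e_i$, the corresponding term is $b_iv_i$ for some $b_i\ge0$.
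\end{lemma}

\begin{proof}
By Lemma \ref{super}, $\partial_i\partial_j\varphi\ge0$ in the interior of $\mathcal W$ for $i\ne j$, in the sense of distributions. Let $\ell'_j=|j|$. Choose $\ell''\in\mathcal L$ so that $q_j=\ell''_j/\ell'_j$ takes different values on different classes. Then
\[
\sum_{i<j}\ell'_i\ell'_j(q_i-q_j)^2\partial_i\partial_j=\partial_{\ell'}\sum_jq_j^2\ell'_j\partial_j-\partial_{\ell''}\sum_jq_j\ell'_j\partial_j .
\]
Apply this to a mollification $\tilde\varphi$ of $\varphi$, and integrate along a translate of $\mathcal L$ against a cutoff $\vartheta\ge0$. Both outer derivatives on the right can be moved onto $\vartheta$, and every term on the left is nonnegative. So, for $i,j$ in different classes,
\[
0\le\int_{\mathcal L}\partial_i\partial_j\tilde\varphi(\ell+u)\vartheta(\ell)\,d\ell\lesssim1.
\]
This is uniform for small $u$ in the interior of $\mathcal C$ and sufficiently fine mollifications.

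Let $\mathcal R$ be a closed rectangle in the interior of $\mathcal C$ with sides parallel to $\one_i$ and $\one_j$. Let $\Delta_\eta(\ell)\ge0$ be the mixed second difference of $\varphi$ over $\ell+\eta\mathcal R$. Integrating the last bound over $u\in\eta\mathcal R$ gives $\int\Delta_\eta\vartheta\lesssim\eta^2$. Summing over dyadic $\eta$, we find that $\eta^{-1}\Delta_\eta(\ell)\to0$ for almost every $\ell$, simultaneously for all rational $\mathcal R$. Thus $\partial_i\partial_j\Phi=0$ for $i,j$ in different classes. Since $\mathcal C$ is convex, $\Phi$ splits as claimed.

By Rademacher's theorem, $\Phi$ is linear on $\mathcal L$ for almost every $\ell$. On $\mathcal L$, each $\Phi_{\mathfrak c}$ is a function of one linear form, and these forms are pairwise nonproportional. Taking differences in directions annihilated by each of the other forms shows that each of these functions is a polynomial. Being Lipschitz, it is linear. This applies in particular to the generators.
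\end{proof}

\begin{lemma}\label{flat}
In Lemma \ref{split}, if $\sum_ib_i<1$, then $\Phi(v)=\sum_ib_iv_i$, where both sums run over the generators.
\end{lemma}

\begin{proof}
Put $\Phi^N=\Phi$. For $\nu<N$, define $\Phi^\nu$ on the admissible weights in the variables of length at most $\nu$ as a subsequential limit
\[
\Phi^\nu(v)=\lim_{T\to\infty}\big(\Phi^{\nu+1}(v,-T)-\Phi^{\nu+1}(0,-T)\big).
\]
Here all variables of length $\nu+1$ are set equal to $-T$, which is admissible for large $T$. Each $\Phi^\nu$ is nondecreasing and Lipschitz, splits over the classes, and satisfies Lemmas \ref{super} and \ref{heis}. We prove by induction that $\Phi^\nu(v)=\sum b_iv_i$. For $\nu=1$ this is Lemma \ref{split}.

Let $\nu\ge2$, and let $e_l=[e_i,e_j]$ have length $\nu$, with $e_i$ a generator. It suffices to show that $\Phi^\nu$ is independent of every such $v_l$, since then $\Phi^\nu=\Phi^{\nu-1}$.

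The indices $i,j,l$ lie in three different classes. The class of $j$ has no element of length $\nu$. Indeed, $\nu-1$ and $\nu$ are coprime, so such a class would contain a generator, whereas generator classes are singletons. The splitting and the induction hypothesis now give $\partial_i\Phi^\nu=b_i$ and $\partial_j\Phi^\nu=b_j$, where $b_j=0$ if $e_j$ is not a generator.

Fix $\tau_0\in\R$, $h>0$ and $T\ge2|\tau_0|+h$. Put
\[
w_i=w_l=\tau_0,\qquad w_j=0,\qquad w_a=T(\nu+1-|a|)\quad(a\ne i,j,l).
\]
Every nonzero bracket of basis elements, other than $\pm[e_i,e_j]$, has a factor $e_a$ with $a\neq i,j,l$. Its components have length greater than $|a|$. Hence the admissibility hypothesis of Lemma \ref{heis} holds. We have
\[
\Phi^\nu(w[\tau])=\Phi^\nu(w)+b_i\tau_1+b_j\tau_2+D(\tau_3),
\]
where $D$ is continuous and nondecreasing, with $D(0)=0$. Choose $\theta$ with $b_j<\theta<1-b_i$. Lemma \ref{heis} gives
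\[
D(h)\le\tfrac12\max_{0\le\tau\le h}\big(D(\tau)-(\theta-b_j)\tau\big)+\tfrac12\max_{0\le\tau\le h}\big(D(\tau)-(1-\theta-b_i)\tau\big).
\]
If $D(h)>0$, both maxima are smaller than $D(h)$. Hence $D(h)=0$.

By the splitting, $D$ is unchanged if we also set $w_i=T\nu$ and $w_j=2T$. So $\Phi^\nu$ is constant for $v_l\in[\tau_0,\tau_0+h]$ when every other variable $v_a$ equals $T(\nu+1-|a|)$. For large $T$ these values exceed those of any given weight. Lemma \ref{super} and monotonicity then show that $\Phi^\nu$ is independent of $v_l$ everywhere.
\end{proof}

\begin{proof}[Proof of Proposition \ref{kak}]
Consider linear weights $\ell$ that give the $s$-generators weights $a+a_i^0$ and the $X$-generators weights $r+r_i^0$. Here $c\le a\le1$, $c\le r\le m+2$, and the offsets $a_i^0,r_i^0$ lie in $(0,c/(m+2))$. Write $\psi(a,r)=\varphi(\ell)$.

Let $\tilde v$ be the restriction of $\varphi$ to weights equal to $M_0$ at every index except the $s$-generators. Let $v(a)$ be its value at $(a+a_i^0)_i$. By Fubini's theorem we can fix the offsets so that, for almost every $(a,r)$, the conclusion of Lemma \ref{split} holds at $\ell$, and both $\varphi|_{\mathcal L}$ and $\tilde v$ are differentiable at the relevant points.

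\medskip
\noindent\textbf{Boundary values.} When $a=1$, the map $\Gamma$ changes by $O(\delta)$ on each set $\{\omega\}_\ell$. Hence $|\Omega'_\ell|\lesssim|\Gamma(\Omega)^\delta|$, and \eqref{contra} gives
\begin{equation}\label{top}
\psi(1,r)\ge\epsilon_0-1+m\kappa .
\end{equation}
The fields $\partial_{s_i}$ and $\partial_s^\alpha X_i\cdot\partial_z$, $|\alpha|\le m$, span the tangent space. By the inverse function theorem, $\{\omega\}_\ell$ contains a Euclidean ball about $\omega$ of radius $\sim\delta^{\mathsf e}$, where
\[
\mathsf e=m\max_i(a+a_i^0)+\max_i(r+r_i^0).
\]
When $a=c$, the set $\Omega'_\ell$ therefore contains an $s$-cube of side $\delta^{O(c)}$ above every point within $\delta^{r+O(c)}$ of the projection of $\Omega'$. That projection has measure at least $|\Omega'|/\alpha$. The ball condition on $A$ gives $|\Omega'_\ell|\gtrsim\delta^{r-1+O(c)}|\Omega'|/\alpha$, that is,
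\begin{equation}\label{bottom}
\psi(c,r)\le r-1-\kappa+O(c).
\end{equation}
The constant in $O(c)$ depends only on $m$ and $k$. Finally, the neighbourhood of $\Omega'$ that defines $v(c)$ has measure $\lesssim|A|=|\Omega|/\alpha$. Thus $v(c)\ge-\kappa$. Since $v\le0$, we get
\begin{equation}\label{vtotal}
v(1)-v(c)\le\kappa .
\end{equation}

\medskip
\noindent\textbf{Differential inequalities.} Let $\one_X$ be the sum of the $\one_i$ over the $X$-generators. Define, along dyadic $\eta$,
\[
\beta(a,r)=\limsup_{\eta\to0}\eta^{-1}\big(\varphi(\ell+\eta\one_X)-\varphi(\ell)\big).
\]
By Lemma \ref{super}, $\beta\ge0$ is nondecreasing in $a$ for every $r$. We claim that almost everywhere
\begin{align}
m\psi_r-\psi_a&\ge m\beta-v'(a),\label{diag}\\
\psi_a&\le v'(a)\qquad\text{if }\beta+v'(a)<1.\label{vert}
\end{align}
Take a blow-up along a sequence that realizes $\beta$. The sum of the $b_i$ over the $X$-generators is then $\beta$. By Lemma \ref{super}, their sum over the $s$-generators is at most $v'(a)$. So Lemma \ref{flat} gives \eqref{vert}.

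For \eqref{diag}, let $\ell_*$ be the linear weight equal to $-1$ on the $s$-generators and to $m$ on the $X$-generators. Then $\Phi(\ell_*)=m\psi_r-\psi_a$. The generators contribute at least $m\beta-v'(a)$ to this value. Classes on which $\ell_*\ge0$ contribute nonnegative amounts.

Any remaining basis element involves at least one $X$-generator and at least $m+1$ $s$-generators. Its $\ell$-weight exceeds $\mathsf e$, by the choice of the offsets. Near $\ell$, changing such coordinates moves points by less than the radius of the Euclidean ball found above. By Lemma \ref{unif}(b), $\varphi$ is locally independent of these coordinates, so their classes contribute zero. This proves \eqref{diag}.

\medskip
\noindent\textbf{Integration.} Let $\epsilon>0$. Choose a step function $q\ge0$ on $[c,1]$ with $\|v'-q\|_1\le\epsilon^2$. We construct a path from $a=1$, $r=2c$ down to $a=c$, crossing one at a time the strips $a_-\le a\le a_+$ on which $q$ is constant.

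Starting at $(a_+,r)$, follow the segment $(a_+-\tau,r+m\tau)$. After an arbitrarily small increase of $r$, inequality \eqref{diag} holds almost everywhere on this segment. If $\beta\ge1-q-\epsilon$ almost everywhere on it, follow it to $a=a_-$.

Otherwise, let $\tau_0$ be the essential infimum of the set of $\tau$ for which $\beta<1-q-\epsilon$. Choose $\tau_1$ in this set, arbitrarily close to $\tau_0$, such that \eqref{vert} holds almost everywhere on the line with second coordinate $r+m\tau_1$. Follow the segment up to $\tau_1$, and then decrease $a$ to $a_-$ with $r$ fixed.

On the slanted parts, apart from the arbitrarily short pieces $[\tau_0,\tau_1]$, inequality \eqref{diag} shows that $\psi-r$ decreases at rate at most $mq+m\epsilon+v'$. On the parts with $r$ fixed, monotonicity in $a$ gives $\beta<1-q-\epsilon$. There \eqref{vert} bounds the rate of decrease by $v'$ wherever $v'\le q+\epsilon$. The remaining values of $a$ have total measure at most $\epsilon$, and $\psi$ is Lipschitz. Letting $\epsilon\to0$ and using \eqref{bottom} and \eqref{vtotal}, we obtain
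\[
\psi(1,2c)-2c\le\sup_r\big(\psi(c,r)-r\big)+(m+1)\big(v(1)-v(c)\big)\le-1+m\kappa+O(c).
\]
For small $c$ this contradicts \eqref{top}.
\end{proof}

\section{Proof of the local smoothing estimate}\label{sec:ls}

In this section $k=1$ and $d=n+1$.

\begin{prop}\label{ls}
Let $\Gamma$ be cinematic of order $m$, and let $\max\{3,m(m+1)\}\le p<\infty$. There is $c>0$ such that, whenever $\widehat f$ is supported in $|\xi|\sim\lambda\ge1$,
\[
\iint|A_tf(x)|^p\,dx\,dt\lesssim\lambda^{-1-c}\|f\|_p^p .
\]
\end{prop}

We may take $\lambda$ large, and we omit errors of size $O(\lambda^{-A})\|f\|_p$ with $A$ arbitrarily large. Write $\xi=(\xi_1,\eta)$. Integration by parts in $s$ removes the frequencies with $|\eta|\ll\lambda$. With $\widehat f(s,\eta)$ denoting the partial Fourier transform, it remains to estimate $\int F_s\,ds$, where
\[
F_s(z)=\int e^{i\ip{Y(z,s)}\eta}a(z,s,\eta)\widehat f(s,\eta)\,d\eta
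\]
and $a$ is a symbol of order zero supported in $|\eta|\sim\lambda$. Put $F_J=\int_JF_s\,ds$ and
\[
g_{l,i}(z,s,\eta)=\ip\eta{d_zY\,\partial_s^lX_i},\qquad g_l=(g_{l,1},g_{l,2}).
\]
Then $g_0=0$ and $\max_{1\le l\le m}|g_l|\sim\lambda$.

Fix a smooth even cutoff $\vartheta$ equal to $1$ on $[-1,1]$. For dyadic $\rho$ with $\lambda^{-1/2}\le\rho\lesssim1$, set
\[
\sigma_\rho=\lambda^{-1}\rho^{-2},\qquad\Theta_\rho=\prod_{l=1}^m\vartheta(\rho\sigma_\rho^l|g_l|).
\]
On $\supp a$, the function $\Theta_\rho$ vanishes for the smallest $\rho$ and equals $1$ for a large constant $\rho$. Decompose $a$ using the differences $\Theta_{2\rho}-\Theta_\rho$. On each piece, $\max_l\sigma_\rho^l|g_l|\sim\rho^{-1}$.

Next decompose dyadically in each $|g_{l,i}|$, down to a floor $c_0\lambda\rho$ with $c_0$ small. This gives $(\log\lambda)^{O(1)}$ symbols. We fix one and still call it $a$. On its support $|g_{l,i}|\sim G_{l,i}$, except that we only have $|g_{l,i}|\lesssim G_{l,i}$ at the floor. The symbol is smooth in $z$ at scale $\rho$. Define
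\[
H(\sigma)=\max_{l,i}G_{l,i}\sigma^l .
\]
Then $H(1)\sim\lambda$, $H(\sigma_\rho)\sim\rho^{-1}$ and $|g_1|\lesssim\lambda\rho$. For $\sigma_\rho\le\sigma\le1$ we have $H(\sigma)\gtrsim\lambda\rho\sigma$, and the maximum is not attained by a term at the floor.

\begin{lemma}\label{fixed}
There is $c_2>0$ such that $\|F_s\|_p^p\lesssim_\epsilon\lambda^\epsilon\rho^{c_2}\|f(s,\cdot)\|_p^p$ for $2\le p<\infty$.
\end{lemma}

\begin{proof}
Let $B$ be a ball of radius $\rho$ with centre $z_B$. For $z\in B$, the function $a(z,s,\cdot)$ is a bump adapted to the convex set
\[
\{\eta:|\eta|\lesssim\lambda,\ |g_{l,i}(z_B,s,\eta)|\lesssim G_{l,i}\text{ for all }l,i\}.
\]
This set contains a ball of radius $\sim\lambda\rho$. So the kernels for $z\in B$ have a common majorant with bounded integral, concentrated at distances $\lesssim(\lambda\rho)^{-1}\le\rho$. This gives an $L^\infty$ bound, and by interpolation it suffices to treat $p=2$.

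Cover $\R^{n-1}$ by $\rho$-balls $B'$, and group the balls $B$ according to a ball $B'$ containing $Y(z_B,s)$. Let $f_{B'}$ be the restriction of $f(s,\cdot)$ to $\lambda^\epsilon B'$. Up to negligible errors, the kernel bound and Plancherel's theorem give
\[
\int_B|F_s|^2\lesssim\rho^2\int_{|\eta|\sim\lambda,\ |g_1(z_B,s,\eta)|\lesssim\lambda\rho}|\widehat{f_{B'}}(\eta)|^2\,d\eta .
\]
Differentiating $d_zY\,X_i=0$ in $s$ gives $g_{1,i}=-X_i\cdot\partial_z\ip\eta{\partial_sY}$. By (C2), on each level surface of $Y(\cdot,s)$ some derivative of $g_1/\lambda$ of bounded order is $\gtrsim1$ in size at each point. The usual sublevel set estimate shows that $|g_1|\lesssim\lambda\rho$ only on a subset of area $\lesssim\rho^{c_2}$. Hence each $\eta$ is counted for $O(\rho^{c_2-2})$ of the balls $B$ over $B'$. Now sum over $B$ and $B'$.
\end{proof}

\begin{lemma}\label{newton}
Let $p\ge m(m+1)$, and let $J_0$ have length $\sigma_0\in[\sigma_\rho,1]$. Then
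\[
\|F_{J_0}\|_p^p\lesssim_\epsilon\lambda^\epsilon\,\frac{\lambda\sigma_0}{H(\sigma_0)^2}\,\sigma_0^{p-1}\int_{J_0}\|F_s\|_p^p\,ds .
\]
\end{lemma}

\begin{proof}
Let $N\sim\lambda^{\epsilon'}$ with $\epsilon'$ small. Repeatedly divide intervals into $N$ equal parts, until their length is within a factor $N$ of $\sigma_\rho$. Call the step that divides intervals $J$ of length $\sigma$ \emph{good} if $N^{2m+3}\sigma_\rho\le\sigma\le N^{-m-2}$ and, for some $j$ and $i$,
\[
H:=H(\sigma)=G_{j,i}\sigma^j\ge N^{m+1}G_{l,i'}\sigma^l\qquad\text{for all }l\ne j\text{ and all }i'.
\]
All but $O_m(1)$ steps are good.

Consider a good step and a ball of radius $\varrho=N^{j+1}/H$ centred at $z_0$. Since $H\gtrsim\lambda\rho\sigma$, we have $\varrho\ll\rho$ and $\lambda\sigma\varrho^2\le1$. Fix $s_J\in J$. By the submersion theorem there is a local diffeomorphism $\Psi$, with $\Psi(0)=z_0$ and $d\Psi(0)=\mathrm{Id}$, such that $Y(\Psi(u),s_J)$ is affine in $u$. For $s\in J$, write
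\[
Y(\Psi(u),s)=Y(z_0,s)+d_zY(z_0,s)u+E(u,s).
\]
The error $E$ vanishes at $s=s_J$ and vanishes to second order at $u=0$. Thus $e^{i\ip E\eta}a(\Psi(u),s,\eta)$ is smooth at scale $\varrho$ for $|u|\lesssim\varrho$.

Let $I$ be one of the $N$ parts of $J$, and multiply $F_I\circ\Psi$ by a bump at scale $\varrho$. Up to a negligible error, its frequencies $\zeta$ then lie within $N^{1/2}/\varrho\le HN^{-j}$ of the points $d_zY(z_0,s)^{T}\eta$. Here $s\in I$, and $\eta$ is in the support of the symbol at some point of the ball.

Take $X=X_i(z_0,\cdot)$. Then $h_\zeta^{(l)}(s)=g_{l,i}(z_0,s,\eta)+O(HN^{-j})$ for $l\le m$. Also $\lambda\sigma^{m+1}\lesssim H\sigma\le HN^{-m-2}$. By Taylor's formula, the hypotheses of Theorem \ref{dec} hold. Summing over the balls gives
\[
\|F_J\|_p^p\lesssim N^{p-1-j(j+1)/2+\epsilon'}\sum_I\|F_I\|_p^p .
\]
Since $j(j+1)/2\ge2j-1$ for every integer $j\ge1$,
\[
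N^{-j(j+1)/2}\le N^{1-2j}=\frac{H(\sigma/N)^2/(\sigma/N)}{H(\sigma)^2/\sigma}.
\]
At the other steps, and on the final intervals, use H\"older's inequality. Compared with this ratio, that loses a total factor $N^{O_m(1)}$. The ratios telescope, and $H(\sigma_\rho)^2/\sigma_\rho\sim\lambda$. Taking $\epsilon'$ small proves the lemma.
\end{proof}

These two lemmas gain a power of $\lambda$ when $\rho$ is a negative power of $\lambda$. For $\rho$ near $1$ we use (C1).

\begin{lemma}\label{gain}
Let $X=(X_1,X_2)$ be a frame of order $m$ satisfying \textup{(C1)}, with $z$ fixed, and let $0<\rho\lesssim1$. Partition the parameter interval into intervals $I$ of length $R^{-1}$ with centres $s_I$. Suppose that $\widehat{F_I}$ is supported in
\[
\mathcal P_I=\{\zeta\in\R^d:|\zeta|\sim1,\ |\ip\zeta{X(s_I)}|\lesssim|I|,\ |\ip\zeta{X'(s_I)}|\gtrsim\rho\}.
\]
Then there are $c,C>0$ such that, for $2d/(d-1)\le p<\infty$,
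\[
\Big\|\sum_IF_I\Big\|_p^p\lesssim\rho^{-C}R^{p-2-c}\sum_I\|F_I\|_p^p .
\]
\end{lemma}

\begin{proof}
Smooth cutoffs to the sets $\mathcal P_I$ have kernels of $L^1$ norm $O(\rho^{-C})$. By interpolation with $L^\infty$, we may take $p=2d/(d-1)\in(2,3]$. Let $K$ be a small fixed power of $R$. By enlarging $C$, we may assume that $\rho^{-1}$ is at most a much smaller power of $R$. The symbol $\lessapprox$ hides factors $\rho^{-C}R^\epsilon$.

At each scale, the sets $\mathcal P_J$ overlap $O(\rho^{-2})$ times. Interpolating between $L^2$ and $L^\infty$ gives \emph{flat decoupling}: separating $L$ intervals of equal length costs $\lessapprox L^{p-2}$ in the $p$th powers of the norms. For lengths at least $K^{-1}$, this also holds on balls of radius $K$, with weights.

From now on $|J|=K^{-1}$ and $F_J=\sum_{I\subset J}F_I$. Split $F_J$ smoothly into pieces $F_{J,Q}$, where $Q$ is a frequency cube of side $K^{-1}$. On each piece, $|\ip\zeta{X_i'}|\gtrsim\rho$ for some $i$. Solve $\ip\zeta{X_i(s)}=0$ for $s$, and substitute in the equation for the other index. This shows that the Fourier support lies within $\rho^{-C}R^{-1}$ of a hypersurface with $C^2$ norm $O(\rho^{-C})$. Its normal is parallel to
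\[
\nu(s,\zeta)=\ip\zeta{X_2'(s)}X_1(s)-\ip\zeta{X_1'(s)}X_2(s),
\]
and the normal direction varies by $O(\rho^{-C}K^{-1})$ on the piece.

Fix a ball $B$ of radius $K$. Call a piece \emph{significant} if its $L^p(w_B)$ norm is at least $K^{-d-2}$ times the largest such norm.

\medskip
\noindent\textbf{Broad case.} Suppose that $d$ significant pieces $F_1,\dots,F_d$ have unit normals with determinant at least $K^{-1/2}$ in absolute value. Then
\[
\Big\|\sum_JF_J\Big\|_{L^p(B)}^p\lesssim K^C\prod_i\|F_i\|_{L^p(w_B)}^{p/d}.
\]
The pieces have bounded frequencies. By the local Bernstein inequality, the right side is at most $K^C$ times an average of integrals $\int_B\prod_i|F_i(\cdot+v_i)|^{p/d}$, where the distribution of the translations $v_i$ does not depend on $B$.

Subdividing the patches and making a linear change of variables reduces to the setting of Theorem \ref{bct}, at a cost $K^C\rho^{-C}$. Apply that theorem on balls of radius $R$, followed by $L^2$ orthogonality of the $F_I$ and H\"older's inequality. The broad balls together contribute
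\[
\lessapprox K^CR^{p/2-1}\sum_I\|F_I\|_p^p .
\]
Since $p/2-1<p-2$, this is acceptable when $K$ is a small enough power of $R$.

\medskip
\noindent\textbf{Narrow case.} Otherwise there is a unit vector $\zeta_1$ with $|\ip{\zeta_1}\nu|\lesssim\theta:=K^{-1/(2d)}$ on all significant pieces. Put
\[
\tilde X=\ip{\zeta_1}{X_2}X_1-\ip{\zeta_1}{X_1}X_2,\qquad h_\zeta=\ip\zeta{\tilde X}.
\]
For $\zeta\in\mathcal P_J$,
\[
h_\zeta(s_J)=O(K^{-1}),\qquad h_\zeta'(s_J)=-\ip{\zeta_1}{\nu(s_J,\zeta)}+O(K^{-1}).
\]
Let $G_J$ be obtained from $F_J$ by the multiplier $\vartheta(h_\zeta'(s_J)/(C\theta))$. This multiplier is bounded on $L^p(w_B)$ and equals $1$ on the significant pieces. Thus the $L^p(B)$ norm of $\sum_J(F_J-G_J)$ is controlled by the largest norm of a piece. Summed over $B$, these terms contribute $\lesssim\sum_{J,Q}\|F_{J,Q}\|_p^p\lesssim\sum_J\|F_J\|_p^p$. We claim that, for some $c'>0$,
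\begin{equation}\label{narrow}
\Big\|\sum_JG_J\Big\|_{L^p(B)}^p\lessapprox K^{p-2-c'}\sum_J\|F_J\|_{L^p(w_B)}^p .
\end{equation}
Summing over $B$ and using flat decoupling from length $K^{-1}$ to length $R^{-1}$ then proves the lemma.

By (C1) and compactness, there is $M\ge2$ with $\max_{l\le M}|h_\zeta^{(l)}(s)|\gtrsim|\zeta\wedge\zeta_1|$. Put $\theta_1=\theta^{1/(3M+2)}$. Since the frame has order $m$, only $O(K\theta_1^{1/m})$ intervals $J$ satisfy $|\ip{\zeta_1}{X(s_J)}|\le\theta_1$. For these, flat decoupling gives \eqref{narrow}.

For the other intervals, $|\zeta\wedge\zeta_1|\gtrsim\theta_1$ on $\mathcal P_J$. Decompose $G_J$ dyadically in $|h_\zeta^{(l)}(s_J)|$, $2\le l\le M$, down to the floor $\theta$. There are $(\log K)^{O(1)}$ pieces. Fix one, with sizes $D_l$. Then $\max_lD_l\gtrsim\theta_1$.

Two of the functions $\sigma\mapsto D_l\sigma^l$ agree at no more than $M^2$ positive values of $\sigma$ in total. Choose $\sigma\in[\theta_1^3,\theta_1^2]$ far from these values on the logarithmic scale. We obtain $j\ge2$ and $N\sim\theta_1^{-c''}$, with $c''=c''(M)>0$ small, such that
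\[
D_j\sigma^j\ge N^M\max\Big\{\theta,\ \sigma^{M+1},\ \max_{l\ne j}D_l\sigma^l\Big\}.
\]
Theorem \ref{dec} therefore applies with the curve $\tilde X$ to the step from length $\sigma$ to length $\sigma/N\geq K^{-1}$. It applies locally on $B$, because thickening the supports by $K^{-1}\le\theta$ preserves its hypotheses. Since $p\le3<j(j+1)$, this step costs $N^{p/2-1+\epsilon}$ in place of $N^{p-2}$. Using flat decoupling above $\sigma$ and below $\sigma/N$ gives \eqref{narrow}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ls}]
Fix a small $c_1\in(0,1/10)$. If $\rho\le\lambda^{-c_1}$, Lemma \ref{fixed} and Lemma \ref{newton} with $\sigma_0=1$ give the bound $\lambda^{\epsilon-1-c_1c_2}\|f\|_p^p$.

Suppose $\rho>\lambda^{-c_1}$. Then $\lambda\sigma_\rho^2\ll\rho^{-1}$, so $|g_1|\sim\lambda\rho$ on the support of the symbol. Put $R=\lambda^{1/4}$. On a ball of radius $\lambda^{-2/3}$, each map $Y(\cdot,s)$ is affine up to $O(\lambda^{-4/3})$. After multiplication by a bump and rescaling by $\lambda$, the functions $F_I$ with $|I|=R^{-1}$ satisfy the hypothesis of Lemma \ref{gain}, up to negligible errors.

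Apply that lemma and sum over the balls. Then apply Lemma \ref{newton} with $\sigma_0=R^{-1}$, and Lemma \ref{fixed}. Since $H(R^{-1})\gtrsim\lambda\rho R^{-1}$, we get
\[
\Big\|\int F_s\,ds\Big\|_p^p\lesssim\lambda^\epsilon\rho^{-C}R^{p-2-c}\cdot\lambda^{-1}\rho^{-2}R\cdot R^{1-p}\|f\|_p^p\lesssim\lambda^{\epsilon-1-c/4+(C+2)c_1}\|f\|_p^p .
\]
Choose $c_1$ and then $\epsilon$ small, and sum over the symbols.
\end{proof}

\section{Proof of the sufficiency part of Theorems \ref{main} and \ref{small}}\label{sec:suf}

\subsection{Preparatory results}
Let $\Pi_j$, $j\ge1$, be smooth Littlewood--Paley projections to $|\xi|\sim2^j$, and let $\Pi_0$ be the low frequency projection.

\begin{prop}\label{decay}
Let $\Gamma$ have order $m$, with $k$ arbitrary. Suppose that the conclusion of Proposition \ref{ls} holds for all large $p$ and all smooth amplitudes supported near $\supp\chi$. Then, for each $m+1<p<\infty$, there are $q<\infty$ and $c>0$ such that
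\[
\|M\Pi_jf\|_p+\|V_q\Pi_jf\|_p\lesssim2^{-cj}\|f\|_p .
\]
\end{prop}

\begin{proof}
Bounded values of $j$ are trivial, so let $\delta=2^{-j}$ be small. For the moment replace $\chi$ by $|\chi|$. Let $F$ be a union of $\delta$-cubes, and let $E=\{M\one_F>\alpha\}$.

Above each $\delta$-cube meeting $E$, choose one $\delta$-cube in $\R^{n+1}$ containing a point at which the average exceeds $\alpha$. Their union $A$ satisfies the ball condition of Proposition \ref{kak}. Above each cube of $A$, choose the same number of $\delta$-cubes in $s$, of total measure $\gtrsim\alpha$, on which $\Gamma$ takes values in $F^{C\delta}$. Proposition \ref{kak} gives
\[
\alpha^{m+1}|E|\lesssim\delta^{-\epsilon}|F| .
\]
Interpolate with $L^\infty$ for functions constant on $\delta$-cubes. Since $|\Pi_jf|$ is dominated by a rapidly convergent sum of translates of the $\delta$-cube averages of $|f|$, we obtain
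\begin{equation}\label{loss}
\|M\Pi_jf\|_{p_0}\lesssim_\epsilon2^{\epsilon j}\|f\|_{p_0}\qquad(p_0>m+1).
\end{equation}

The derivative $\partial_tA_t\Pi_jf$ is a finite sum of averages of $\Pi_jf$ and $\nabla\Pi_jf$ with smooth amplitudes. So the hypothesis and \eqref{sob} give, for each large $p_1$ and some $c>0$,
\begin{equation}\label{large}
\|M\Pi_jf\|_{p_1}+\|V_{p_1}\Pi_jf\|_{p_1}\lesssim2^{-cj}\|f\|_{p_1}.
\end{equation}
Choose $m+1<p_0<p<p_1$. Linearize $M$ by a measurable choice of $t(x)$, and interpolate \eqref{loss} with \eqref{large}. For the variation, fix measurable times $t_1(x)<\dots<t_L(x)$, and interpolate the resulting vector of differences between $L^{p_0}(\ell^\infty)$ and $L^{p_1}(\ell^{p_1})$. The bounds are independent of these choices. Taking $\epsilon$ small completes the proof.
\end{proof}

\subsection{Proof of sufficiency}

\begin{proof}[Proof of Theorem \ref{main}]
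Combine Propositions \ref{ls} and \ref{decay}, and sum in $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
By a partition of unity, assume that $\chi$ is supported close to $(x_0,s_0)$. For $x_1$ near $x_0$, consider the rescaled families
\[
\Gamma^l(x,t,s)=2^l\big(\Gamma(x_1+2^{-l}x,2^{-l}t,s)-x_1\big),\qquad|x|\lesssim1,\quad t\sim1 .
\]
They converge smoothly to $x+t\gamma_{x_1}(s)$ as $l\to\infty$, uniformly in $x_1$. So they have order $m$, uniformly for large $l$.

To verify the other hypothesis of Proposition \ref{decay}, we foliate by curves. The Taylor series at $s_0$ of the functions $\ip\xi{\gamma_{x_0}(s)-\gamma_{x_0}(s_0)}$ form an $n$-dimensional space. Order monomials lexicographically, comparing first the exponent of the last variable. The least monomials of the nonzero series in this space form a finite set. Hence, for a large integer $b$, no nonzero series in the space vanishes after the substitution
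\[
s-s_0=(\sigma,\sigma^b,\dots,\sigma^{b^{k-1}}).
\]
The resulting curve is regular and of finite type at $\sigma=0$. The same is true, uniformly, for nearby $x_1$ and $\sigma$ and for small translations of the last $k-1$ coordinates of $s$. The dilates of these curves are cinematic. Hence so are the corresponding families of curves in $\Gamma^l$, for large $l$. Proposition \ref{ls} and Minkowski's inequality in the remaining $k-1$ variables give the required hypothesis.

Let $I_l=[2^{-l},2^{1-l}]$. Write $\|\cdot\|_{I_l}$ for the sum of the supremum and the $q$-variation over $I_l$. Apply Proposition \ref{decay} to $\Gamma^l$ on each cube of side $2^{-l}$, and sum using the rapid decay of the kernels. For large $l$, all $j\ge1$ and some $q\ge p$, we get
\[
\big\|\,\|A_t\Pi_{l+j}f\|_{I_l}\big\|_p\lesssim2^{-cj}\|\Pi_{l+j}f\|_p .
\]
Put $\bar\chi(x)=\int\chi(x,s)\,ds$. For $i\le l$, the mean value theorem and the maximal function of Hardy and Littlewood give
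\[
\big\|\,\|(A_t-\bar\chi)\Pi_if\|_{I_l}\big\|_p\lesssim2^{i-l}\|\Pi_if\|_p .
\]
Let $\Pi_{\le l}=\sum_{i\le l}\Pi_i$ and $\mathcal E_l=\|A_tf-\bar\chi\,\Pi_{\le l}f\|_{I_l}$. Since $p>2$, the last two estimates and Young's inequality give
\[
\sum_l\|\mathcal E_l\|_p^p\lesssim\sum_i\|\Pi_if\|_p^p\lesssim\|f\|_p^p .
\]
Since $q\ge p$, we have pointwise
\[
Mf+V_qf\lesssim\sup_l|\Pi_{\le l}f|+\|(\Pi_{\le l}f)_l\|_{v_q}+\Big(\sum_l\mathcal E_l^p\Big)^{1/p}.
\]
The first two terms are bounded on $L^p$ because $q>2$; see \cite{JSW}. This proves the estimates. The last assertion of the theorem was proved in Section \ref{sec:nec}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGHS1} D. Beltran, S. Guo, J. Hickman and A. Seeger, \emph{Sobolev improving for averages over curves in $\R^4$}, Adv. Math. 393 (2021).
\bibitem{BGHS2} D. Beltran, S. Guo, J. Hickman and A. Seeger, \emph{Sharp $L^p$ bounds for the helical maximal function}, Amer. J. Math. 147 (2025).
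\bibitem{BH} D. Beltran and J. Hickman, \emph{A counterexample for local smoothing for averages over curves}, Proc. Amer. Math. Soc., to appear.
\bibitem{BHS} D. Beltran, J. Hickman and C. D. Sogge, \emph{Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds}, Anal. PDE 13 (2020).
\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. 196 (2006).
\bibitem{B1} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. 47 (1986).
\bibitem{B2} J. Bourgain, \emph{$L^p$-estimates for oscillatory integrals in several variables}, Geom. Funct. Anal. 1 (1991).
\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016).
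\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).
\bibitem{CPZ} A. Cohen, C. Pohoata and D. Zakharov, \emph{Lower bounds for incidences}, Invent. Math. 240 (2025).
\bibitem{EK} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003).
\bibitem{GMO} S. Gan, D. Maldague and C. Oh, \emph{Sharp local smoothing estimates for curve averages}, arXiv:2507.09696.
\bibitem{GOS} S. Gan, C. Oh and J. Shin, \emph{Sharp helical maximal estimates in all dimensions}, arXiv:2610.37250.
\bibitem{GS} A. Ghosh and K. Shuin, \emph{Variation bounds for averages over nondegenerate curves}, arXiv:2611.24746.
\bibitem{GSW} L. Guth, N. Solomon and H. Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. 29 (2019).
\bibitem{JSW} R. L. Jones, A. Seeger and J. Wright, \emph{Strong variational and jump inequalities in harmonic analysis}, Trans. Amer. Math. Soc. 360 (2008).
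\bibitem{KS} T. Keleti and P. Shmerkin, \emph{New bounds on the dimensions of planar distance sets}, Geom. Funct. Anal. 29 (2019).
\bibitem{KLO1} H. Ko, S. Lee and S. Oh, \emph{Maximal estimates for averages over space curves}, Invent. Math. 228 (2022).
\bibitem{KLO2} H. Ko, S. Lee and S. Oh, \emph{Sharp smoothing properties of averages over curves}, Forum Math. Pi 11 (2023).
\bibitem{LV} S. Lee and A. Vargas, \emph{On the cone multiplier in $\R^3$}, J. Funct. Anal. 263 (2012).
\bibitem{MS} W. P. Minicozzi II and C. D. Sogge, \emph{Negative results for Nikodym maximal functions and related oscillatory integrals in curved space}, Math. Res. Lett. 4 (1997).
\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields I}, Acta Math. 155 (1985).
\bibitem{OW} C. Oh and J. Woo, \emph{Improved $L^p$ bounds for the helical maximal function in dimensions $n\ge5$}, arXiv:2609.17466.
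\bibitem{PS1} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007).
\bibitem{PS2} M. Pramanik and A. Seeger, \emph{$L^p$-Sobolev estimates for a class of integral operators with folding canonical relations}, J. Geom. Anal. 31 (2021).
\bibitem{RS} L. P. Rothschild and E. M. Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. 137 (1976).
\bibitem{So} C. D. Sogge, \emph{Propagation of singularities and maximal functions in the plane}, Invent. Math. 104 (1991).
\bibitem{St} E. M. Stein, \emph{Maximal functions I. Spherical means}, Proc. Nat. Acad. Sci. U.S.A. 73 (1976).
\bibitem{TW} T. Tao and J. Wright, \emph{$L^p$ improving bounds for averages along curves}, J. Amer. Math. Soc. 16 (2003).
\bibitem{Z} J. Zahl, \emph{On maximal functions associated to families of curves in the plane}, arXiv:2307.05894.
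\end{thebibliography}

\end{document}
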